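# Graphs with No $K_t$ Minor are $2.37t$-List-Colorable for Large $t$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2020, Postle proved that graphs with no $K_t$ minor are $O(t(\log\log t)^6)$-list-colorable. A linear bound was obtained in 2026, and its constant has since been made explicit. A construction of Steiner shows that the constant is at least $2$. We prove that every graph with no $K_t$ minor is $\left(\frac{3+\sqrt3}{2}+o(1)\right)t$-list-colorable, where $\frac{3+\sqrt3}{2}=2.366\ldots$. For large $t$, this is smaller even than Norin's bound of $3t-5$ for ordinary coloring.

## 1. Introduction

We consider only finite simple graphs. Hadwiger [Had43] conjectured that $t-1$ colors suffice to color a graph with no $K_t$ minor. Kostochka [Kos84] and Thomason [Tho84] showed that $O(t\sqrt{\log t})$ colors suffice, and a series of improvements led to the bound $O(t\log\log t)$ of Delcourt and Postle [DP25].

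In 2026, OpenAI [OAI26a] disproved the conjecture, while Norin and Steiner [NS26] proved its linear weakening. Norin then found a small constant.

**Theorem 1.1** ([Nor26]). *For $t\ge2$, every graph with no $K_t$ minor is $(3t-5)$-colorable.*

Wood [Woo26] improved the additive term and proved an analogous bound for odd minors.

### 1.1 List Hadwiger's

For $f:V(G)\to\mathbb R$, a graph $G$ is *$f$-list-colorable* if, whenever each vertex $v$ has a list $L(v)$ of at least $f(v)$ colors, $G$ can be properly colored from these lists. Voigt [Voi93] showed that the list version of Hadwiger's conjecture fails for planar graphs. Kawarabayashi and Mohar [KM07] conjectured that a linear bound holds nonetheless. Our starting point is the following theorem of Postle.

**Theorem 1.2** ([Pos20]). *Graphs with no $K_t$ minor have list chromatic number $O(t(\log\log t)^6)$.*

OpenAI [OAI26b] proved the conjecture of Kawarabayashi and Mohar, and Gu and Xu [GX26a] shortened the proof. Postle and Wood [PW26] obtained the explicit bound $219(t-1)$ for list coloring. A later version of their paper, with Oum, refines the method and reaches $30(t-1)$ for ordinary coloring.

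In the other direction, Steiner strengthened a construction of Barát, Joret and Wood [BJW11] as follows.

**Theorem 1.3** ([Ste22]). *There are graphs with no $K_t$ minor and list chromatic number at least $(2-o(1))t$.*

Steiner asked whether lists of size $2t$ always suffice. Throughout the paper, let
$$\lambda:=\frac{3+\sqrt3}{2}=2.366\ldots$$
Our main result is the following.

**Theorem 1.4.** *For every $\varepsilon>0$ and all sufficiently large $t$, every graph with no $K_t$ minor is $(\lambda+\varepsilon)t$-list-colorable.*

This determines the optimal constant to within a factor of $1.19$. We do not reach the constant $2$, so Steiner's question is not settled here. The loss occurs in a single inequality, which we identify after Lemma 4.2.

#### Notation

We write $\mathsf v(G)$ for the number of vertices of $G$, $N(S)$ for the set of vertices outside $S$ with a neighbor in $S$, and $N[v]$ for $N(v)\cup\{v\}$. For a weight function $u$, we let $u(S)=\sum_{v\in S}u(v)$. A *complete model* is a family of disjoint, pairwise adjacent, connected vertex sets. It is *rooted at $X$* if it has $|X|$ members, each containing exactly one vertex of $X$. The random induced subgraph $H_p$ keeps each vertex of $H$ independently with probability $p$.

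A *distribution on $H$* is a probability distribution $\mu$ on the independent sets of $H$. We write $\mu[I]$ for the probability of $I$ and $\mu(S)=\sum_{I\supseteq S}\mu[I]$, abbreviated to $\mu(v)$ and $\mu(xy)$ for singletons and pairs. To *thin* $\mu$ is to delete the vertices of the random set independently with prescribed probabilities. Thinning can lower each $\mu(v)$ to any desired nonnegative value, and it increases no $\mu(S)$.

Logarithms are natural. We take $\varepsilon\in(0,1/100)$ fixed and let $t\to\infty$. A quantity is *polylogarithmic* if it is at most $\log^Ct$ for a fixed $C$. We put $r:=\lceil(\log\log t)^4\rceil$.

## 2. Outline of Proof

### 2.1 Main Technical Theorem

We color the graph piece by piece, and the vertices of a piece lose colors to their previously colored neighbors. If these neighbors root a complete model outside the piece, then the piece needs correspondingly fewer colors. The next definition records this.

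**Definition 2.1.** A function $d:V(H)\to\mathbb Z_{\ge0}$ is *admissible* for $H$ if there are a graph $G$ with no $K_t$ minor and a possibly empty clique $K$ of $G$ such that $G-K=H$ and each $v\in V(H)$ has at least $d(v)$ neighbors in $K$.

Note that an admissible $d$ satisfies $d(v)<t$.

**Theorem 2.2.** *Fix $C\ge1$. Let $\mathsf v(H)\le\exp(\log^Ct)$, let $d$ be admissible for $H$, and let $\log^{-C}t\le p\le1$. Then with probability at least $1-e^{-\sqrt t}$, the graph $H_p$ is $p((\lambda+\varepsilon)t-d)$-list-colorable.*

### 2.2 Outline of Proof of the Main Technical Theorem

The proof rounds a fractional coloring whose color classes rarely overlap in more than one vertex.

**Definition 2.3.** A graph $H$ is *small* if $\mathsf v(H)/t$ is polylogarithmic. For $\theta\ge1$ and a measure $\mu$ on the independent sets of $H$, let
$$\mathcal E_\theta(\mu)=\sum_{I,J:\ |I\cap J|\ge2}\mu[I]\,\mu[J]\,\theta^{|I\cap J|}.$$
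For fixed $c\in(0,1)$, a distribution $\mu$ is *$c$-diffuse* if the sizes of the sets in its support and the numbers $t\mu(v)$ are polylogarithmic, and $\mathcal E_\theta(\mu)\le t^{-1-c}$ for $\theta=e^{cr}$.

Thinning preserves diffuseness. Our two main lemmas are as follows.

**Lemma 2.4.** *Let $H$ be small and let $d$ be admissible for $H$. Then one can delete $o(t)$ vertices of $H$ so that the remaining graph has a $\frac1{200}$-diffuse distribution $\mu$ with $\mu(v)=1/((\lambda+\varepsilon)t-d(v))$ for every vertex $v$.*

**Lemma 2.5.** *Let $H$ be small, let $d$ be admissible for $H$, and let $1/p$ be polylogarithmic. Then with probability at least $1-\exp(-t^{2/3})$, the graph $H_p$ is $p((\lambda+\varepsilon)t-d)$-list-colorable.*

Lemma 2.4 builds on the proof by Reed and Seymour [RS98] that graphs with no $K_t$ minor have fractional chromatic number at most $2(t-1)$. They grow pairwise adjacent connected sets, called eggs, each containing a heavy independent set, called its yolk. To obtain diffuseness, we enlarge an egg only when there are many ways to do so. A new egg may then miss a few of the old ones. We show that the new egg can be taken to be a path, and that one extra vertex at each end repairs all the missing adjacencies.

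Norin and Steiner [NS26] rounded a fractional coloring after forbidding a sparse set of pairs, and we use that idea too. Sampling one independent set for each color, with the colors split into random bins, follows Gu and Xu and OpenAI (see [PW26, Section 2]).

### 2.3 Outline of Paper

Section 3 lists the known results that we use, and Section 4 proves four structural lemmas. We prove Lemma 2.4 in Section 5, Lemma 2.5 in Section 6, and Theorem 2.2 in Section 7. In Section 8 we deduce Theorem 1.4.

## 3. Previous Results

### 3.1 Density and Decompositions

We need only the following weak form of the Kostochka–Thomason bound.

**Theorem 3.1** ([Kos84, Tho84]). *For large $t$, a graph $G$ with no $K_t$ minor has at most $t\log t\cdot\mathsf v(G)$ edges.*

We also use the padded decompositions of Conroy and Filtser.

**Theorem 3.2** ([CF25]). *There are absolute constants $c_0,C_0>0$ with the following property. If $G$ has no $K_t$ minor and $\Delta>0$, then there is a random partition of $V(G)$ such that*

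- *any two vertices in the same part are at distance at most $\Delta$ in $G$, and*
- *for each vertex $v$ and $0\le\beta\le c_0$, the ball of radius $\beta\Delta$ about $v$ lies in one part with probability at least $\exp(-C_0\beta\log t)$.*

### 3.2 Probabilistic Tools

We use the Chernoff–Hoeffding bounds and the following standard facts (see [AS16, SJ89]).

- **McDiarmid's inequality.** If $\xi$ is a function of $n$ independent variables, each affecting it by at most $1$, then $\Pr(|\xi-\mathbb E\xi|\ge a)\le2e^{-2a^2/n}$.
- **The Local Lemma.** Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but $D$ of the others. If $ep(D+1)\le1$, then with positive probability none of them occurs.
- **Mixing.** If a lazy symmetric Markov chain on $n$ states has conductance at least $\Phi$, then its $\tau$-step transition probabilities differ from $1/n$ by at most $(1-\Phi^2/2)^\tau$.

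## 4. Preliminaries

### 4.1 A Path Lemma

In this subsection the vertices have positive weights $u$.

**Definition 4.1.** An *extension* of a vertex set $N$ is a pair $(Z,Y)$ such that $Z$ is connected and meets $N$, the set $Y\subseteq Z\setminus N$ is independent, and $u(Z)\le\lambda u(Y)$.

An induced path $P=x_0\ldots x_m$ is *cheap* if $m=0$, or if $m$ is even and
$$u(P)+u(x_0)+u(x_m)\le\lambda\,u(\{x_0,x_2,\ldots,x_m\}).$$
It *serves* $N$ if $N$ contains an end of $P$ or at least two vertices of $P$.

**Lemma 4.2.** *Let $G$ be a connected graph of diameter at most $\rho$. Let $\mathcal N$ be a family of nonempty vertex sets, none of which has an extension $(Z,Y)$ with $|Z|\le3\rho+1$. Then some cheap path with at most $2\rho+1$ vertices serves every member of $\mathcal N$.*

*Proof.* Call $y$ a *sole contact* of a connected set $T$ if $T\cap N=\{y\}$ for some $N\in\mathcal N$. Suppose that $|T|\le3\rho+1$.

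Every induced path in $T$ between two sole contacts has even length. Otherwise its heavier color class avoids one end, and so gives an extension. This observation comes from [RS98].

We claim that $T$ has at most two sole contacts. Suppose it has three, $y_1,y_2,y_3$, and replace $T$ by a minimal connected subset containing them.

Suppose first that $G[T]$ has a block $O$ with at least three vertices. For $v\in O$, let $T_v$ be the component of $G[T]-(O\setminus\{v\})$ containing $v$. The sets $T_v$ are disjoint, and by minimality each contains some $y_i$. Hence $O$ is a triangle. Take a shortest path in each $T_v$ from $v$ to its $y_i$. Two of these have the same parity, and together they form an induced path of odd length between sole contacts, a contradiction.

So $G[T]$ is a tree whose leaves are among the $y_i$, and it has a bipartition $(A,B)$ with $y_1,y_2,y_3\in A$. Say that $y_2$ and $y_3$ are leaves. The pair $(T,A\setminus\{y_i\})$ is not an extension of the member meeting $T$ in $y_i$. Since $\lambda\ge2$, this gives
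$$u(A)-u(B)<2u(y_i)\qquad(i=2,3).$$
The pair $(T\setminus\{y_2,y_3\},B)$ is not an extension of the member meeting $T$ in $y_1$, so $u(A)-u(B)>u(y_2)+u(y_3)$. This contradiction proves the claim.

Now take a breadth-first spanning tree of $G$, and a minimal nonempty subtree meeting every member of $\mathcal N$. Three leaves of this subtree would be sole contacts of the subtree joining them, which has at most $3\rho+1$ vertices. So it is a path, with at most $2\rho+1$ vertices. Within its vertex set, choose a minimal nonempty connected set $P$ meeting every member of $\mathcal N$. We may assume that $|P|\ge2$.

Every vertex of $P$ that is not a cutvertex of $G[P]$ is a sole contact. A connected graph with at most two such vertices is a path. Hence $P$ is an induced path $x_0\ldots x_m$ whose sole contacts are exactly its ends. Thus $m$ is even and $P$ serves every member of $\mathcal N$.

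Let $a$ and $b$ be the total weights of the vertices with even and odd index, respectively, and let $w=u(x_0)+u(x_m)\le a$. Assume that $u(x_m)\ge u(x_0)$. Put $\kappa=\lambda-1$, and note that $\kappa=1+\frac1{2\kappa}$. The set $P-x_m$, together with the vertices of odd index, is not an extension of the member meeting $P$ in $x_0$. Hence $\kappa b<a-w/2$, and therefore
$$b+w<\frac a\kappa+\Big(1-\frac1{2\kappa}\Big)w\le\Big(1+\frac1{2\kappa}\Big)a=\kappa a.$$
So $P$ is cheap. ∎

The last display is the only place in the paper where we need $\lambda>2$. Lemma 4.2 is false for any smaller value of $\lambda$: take a path with weights $1,\sqrt3-1,1$, and let $\mathcal N$ consist of its two ends as singletons.

### 4.2 Small Components

The next proof combines the separator method of Plotkin, Rao and Smith [PRS94] with the random-walk branch sets of Krivelevich and Nenadov [KN21].

**Lemma 4.3.** *Let $A\ge\log t$ be an integer. Let $G$ have no $K_t$ minor, maximum degree at most $At$, and $n\le e^A$ vertices. Then one can delete at most $6tn/A$ edges so that every component has at most $A^{50}t$ vertices.*

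*Proof.* It suffices to show that if $x:=n/t>A^{50}$, then $G$ has a cut with at most $2tn/A^2$ edges whose sides have size at most $2n/3$. The lemma then follows by recursion of depth at most $3A$.

Put $\ell=\lceil x^{2/3}\rceil$ and $\tau=A^8$. We maintain a set $R$, initially $V(G)$, and a complete model disjoint from $R$. Each member $B$ of the model will satisfy $\ell/A^2\le|B|\le\ell\tau$, and no vertex will have more than $A^2\tau$ neighbors in $B$. While $|R|>2n/3$, perform the first available operation.

1. Remove from $R$ a nonempty set $S$ with $|S|\le|R|/2$ that sends at most $t|S|/A^2$ edges to $R\setminus S$.
2. Discard a member $B$ of the model that sends at most $t|B|/A^2$ edges to $R$.
3. Move a subset of $R$ into the model as a new member.

We show that the third operation is possible when the first two are not. Consider the random walk on $G[R]$ that follows each incident edge with probability $1/(2At)$ and otherwise stays put. Its conductance is at least $1/(2A^3)$, so its $\tau$-step transition probabilities lie in $[1/(2n),3/n]$. Let $B$ consist of the first $\ell\tau$ positions of the walk, started uniformly.

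Split the times into residue classes modulo $\tau$. Within a class, each position lies in a given set $N[v]$ with conditional probability at most $1/\ell$. So the class makes $A^2$ visits to $N[v]$ with probability at most $1/(A^2)!$. With probability $1-o(1)$, therefore, every closed neighborhood is visited at most $A^2\tau$ times. This gives both required bounds on $B$.

Each existing member has at least $t\ell/A^{14}$ neighbors in $R$. The walk misses all of them with probability at most $\exp(-\ell^2/(2xA^{14}))\le e^{-A^2}=o(1/t)$. Thus some choice of $B$ can be added to the model.

At the end, $n/3\le|R|\le2n/3$. The sets removed by the first two operations send at most $tn/A^2$ edges to $R$. The final model has fewer than $t$ members, so it sends at most $t\cdot\ell\tau\cdot At\le tn/A^2$ edges to $R$. ∎

### 4.3 Completing Neighborhoods

The next two lemmas supply admissible functions. The contraction argument in the first and the raising procedure in the second adapt ideas of Gu and Xu [GX26b]; see also the bipartite density bound of Norin and Postle [NP20].

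**Lemma 4.4.** *Let $G$ have no $K_t$ minor, let $X,W\subseteq V(G)$ be disjoint with $|W|\le N$, and let $b$ be a positive integer. Then there is $Y\subseteq W$ with*
$$|Y|\le b\lceil\log^3t\rceil(b\log_2N+1)\,|X|$$
*such that the following holds. For every connected $T\subseteq W\setminus Y$ with $|T|\le b$, the graph $G[X\cup Y]$ has a complete model rooted at all but at most $\varepsilon t$ vertices of $N(T)\cap X$.*

*Proof.* We may assume that $X\ne\emptyset$. Say that $Y$ *settles* $T$ if $Y$ meets $T$ or the stated model exists. Put $m=|X|\lceil\log^3t\rceil$. We first show that among any $m$ connected sets $T_1,\ldots,T_m\subseteq W$, at least half are settled by the union of the others.

We need only consider the sets that are disjoint from all the others. For each of them choose $X_i\subseteq N(T_i)\cap X$ of size $\min\{2t,|N(T_i)\cap X|\}$.

Start with the vertices of $X$ as singleton *classes*. An unused set $T_i$ *covers* a pair of classes if $X_i$ meets both. While some pair is covered by at least one and at most $t\log^2t$ unused sets, use one such set to join the two classes into one connected class. There are at most $|X|$ joins, and each lowers the number of classes met by $X_i$ for at most $t\log^2t$ unused sets. So, with at most $|X|(1+\varepsilon^{-1}\log^2t)\le m/2$ exceptions, $T_i$ is unused and $X_i$ meets at least $|X_i|-\varepsilon t$ classes.

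Fix such an $i$. Add each other unused $T_j$ with $X_j\neq\emptyset$ to a uniformly random class met by $X_j$. Two classes met by $X_i$ remain nonadjacent with probability at most $(1-\frac1{2t})^{t\log^2t-1}=o(t^{-2})$. Hence some outcome gives a complete model rooted at all but at most $\varepsilon t$ vertices of $X_i$. Since $G$ has no $K_t$ minor, $|X_i|<2t$. Thus $X_i=N(T_i)\cap X$, and $T_i$ is settled.

Now start with $Y=\emptyset$. Choose $T_1,\ldots,T_m$ independently and uniformly from the unsettled connected subsets of $W$ of size at most $b$. By symmetry, $T_1\cup\dots\cup T_{m-1}$ settles $T_m$ with probability at least $1/2$. So we can halve the number of unsettled sets by adding at most $mb$ vertices to $Y$. Initially there are at most $N^b$ such sets, and the lemma follows. ∎

**Lemma 4.5.** *Fix a positive integer $M$, and let $G$ have no $K_t$ minor. There is a function $\operatorname{ht}:V(G)\to\mathbb Z_{\ge0}$ with the following properties, where $V_j=\{v:\operatorname{ht}(v)\ge j\}$.*

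(i) *Every vertex $v$ has at most $t^{5M+8}$ neighbors of height at least $\operatorname{ht}(v)-M$.*

(ii) *If the vertices of $Q\subseteq V(G)\setminus V_j$ are pairwise at distance at most $t-2$ in $G-V_j$, then $v\mapsto|N(v)\cap V_{j+1}|$ is admissible for $G[Q]$.*

*Proof.* Start with all heights zero and with empty families of paths $\mathcal P_j$. Apply the following rules for as long as possible.

- If $v$ violates (i), raise its height by one.
- Suppose that two nonadjacent vertices of $V_{j+1}$ are not the ends of a member of $\mathcal P_j$, but are joined by a path of length at most $t$ whose interior avoids $V_j$. Raise this interior to height $j$ and add the path to $\mathcal P_j$.

A path leaves $\mathcal P_j$ as soon as one of its interior vertices rises above $j$.

At any moment let $n_j=|V_j|$, and consider $j\ge1$. The paths ever placed in $\mathcal P_j$ have disjoint interiors, so at most $n_{j+1}$ of them have left. By Theorem 3.1, at most $t^2n_{j+1}$ remain. A vertex brought to height $j$ by the first rule has degree more than $t^{5M+8}$ in $G[V_{j-M-1}]$. Applying Theorem 3.1 again, we obtain
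$$n_j\le t^4n_{j+1}+2t^{-5M-6}n_{j-M-1}.$$
If $j\ge1$ maximized $t^{5j}n_j$ over all integers $j$, the right side would be at most $3n_j/t$. Hence $t^{5j}n_j\le\mathsf v(G)$ for all $j$. The heights are therefore bounded, and the procedure stops.

Now (i) holds. For (ii), contracting the paths of $\mathcal P_j$ to edges makes $N(Q)\cap V_{j+1}$ a clique and leaves $Q$ intact. ∎

## 5. Finding a Diffuse Fractional Coloring

In this section $H$ is small, and $G$ and $K$ witness that $d$ is admissible. Fix $C\ge1$ with $\mathsf v(H)\le n:=t\log^Ct$, and put
$$\gamma=\frac{t^2}{n^2\log t},\quad \phi=\frac1{(\log\log t)^2},\quad s=\Big\lceil\frac{n\log t}t\Big\rceil,\quad s^*=s\lceil\log t\rceil,\quad h=\lceil(1+2\varepsilon)t\rceil.$$

For the next two lemmas, let $u:V(H)\to[\gamma,1]$ be a weight function, and let $F$ be a graph on $V(H)$ with maximum degree at most $t^{1/50}$. For $S\subseteq R\subseteq V(H)$, let $S^+$ be the set of vertices of $R\setminus S$ with at least $\gamma|S|$ neighbors in $S$. We call $R$ *expanding* if

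- $|R|>\gamma t$ and $H[R]$ has minimum degree at least $\gamma|R|$, and
- $u(S^+)>\phi u(S)$ for every nonempty $S\subseteq R$ with $u(S)\le\frac23u(R)$.

The following lemma creates new eggs.

**Lemma 5.1.** *Let $R$ be expanding. For fewer than $t$ indices $i$, let $N_i,X_i\subseteq R$ satisfy $|N_i|\ge\gamma|R|$ and $|X_i|\le t^{1/20}$. Suppose that $Y$ meets $X_i$ whenever $(Z,Y)$ is an extension of $N_i$ in $H[R]$ with $|Z|\le r$ and $Y$ independent in $F$.*

*Then there are a connected set $Z\subseteq R$ meeting every $N_i$ and a set $Y\subseteq Z$ independent in $H\cup F$ such that $1\le|Z|\le r$ and $u(Z)\le\lambda u(Y)$.*

*Proof.* Let $U$ contain each vertex of $R$ independently with probability $\pi=\log^2t/(\gamma^3t)=t^{-1+o(1)}$. With probability $1-o(1)$ the following hold.

(a) $H[U]$ is connected with diameter at most $(r-1)/3$, and $U$ meets every $N_i$.

(b) $U$ is independent in $F$ and meets each $X_i$ at most once, and each vertex of $U$ lies in at most $t^{1/10}$ of the sets $X_i$.

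For (b), the expected numbers of violations of the three conditions are at most $nt^{1/50}\pi^2$, $t^{1+1/10}\pi^2$ and $t^{19/20}\pi$.

For (a), start from $S=N[v]\cap R$ and repeatedly replace $S$ by $S\cup S^+$. After $O((\log\log t)^3)$ steps we reach a set $S_v$ of weight more than $\frac23u(R)$. Consider the sets $N_i$, the intersections $S_v\cap S_{v'}$, and the sets $N(x)\cap S$ for $x\in S^+$ that arise along the way. There are $t^{O(1)}$ of them, each of size at least $\gamma^3t$, so $U$ meets them all with probability $1-o(1)$. For $v,v'\in U$, we can then walk within $U$ from a vertex of $S_v\cap S_{v'}$ back to each of $v$ and $v'$. This proves (a).

Call a cheap path $P$ in $H[R]$ with at most $r-2$ vertices *fine* if its vertex set satisfies (b) and it serves every $N_i$ with $X_i\cap P=\emptyset$. We claim that $U$ contains a fine path with probability $1-o(1)$.

Given (a), Lemma 4.2 yields a cheap path in $H[U]$ with at most $r-2$ vertices that serves every $N_i$ with $X_i\cap U=\emptyset$. Now consider any path $P$ in $H[R]$ with at most $r$ vertices that fails to serve some $N_i$ with $X_i\cap P=\emptyset$, and fix one such index $i(P)$ in advance. The probability that $U$ contains some such $P$ and also meets $X_{i(P)}$ is at most
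$$r(n\pi)^r\cdot\pi t^{1/20}=o(1).$$
Together with (b), this proves the claim.

Consequently, for some $k\le r-2$ there are at least $\pi^{-k}/(2r)=t^{k-o(1)}$ fine paths with $k$ vertices.

First suppose that $k=1$. A sample of density $\pi\log t$ also satisfies (a) and (b), and contains two fine vertices, with probability $1-o(1)$. Let $Z$ be a shortest path between them in this sample, and let $Y$ be its heavier color class. Each $X_i$ avoids one of the two fine vertices, and that vertex lies in $N_i$. So $Z$ and $Y$ are as required.

Now suppose that $k\ge2$, and regard the fine paths with $k$ vertices as sequences. A *line* consists of all sequences with prescribed entries in all but one position. While some line contains at least one but fewer than $\sqrt t$ of the remaining paths, delete those paths. At most $kn^{k-1}\sqrt t=t^{k-1/2+o(1)}$ paths are deleted, so some remain. Choose a remaining path $P=x_0\ldots x_m$ with $u(x_0)+u(x_m)$ maximum.

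For each $j$, the sets $X_i$ containing $x_j$ cover at most $t^{3/20}$ vertices. So there is a vertex $x_j'$ outside all of them such that replacing $x_j$ by $x_j'$ gives a remaining path $P_j$. By the choice of $P$, we have $u(x_0')\le u(x_0)$ and $u(x_m')\le u(x_m)$. Let
$$Z=P\cup\{x_0',x_m'\},\qquad Y=\{x_0,x_2,\ldots,x_m\}.$$
Then $Z$ is connected, and $u(Z)\le\lambda u(Y)$ since $P$ is cheap.

Suppose that $N_i$ misses $P$. As $P$ is fine, $X_i\cap P=\{x_j\}$ for some $j$. Then $P_j$ avoids $X_i$, and so it serves $N_i$. Its only possible vertex in $N_i$ is $x_j'$, so $j\in\{0,m\}$ and $x_j'\in N_i$. Thus $Z$ meets every $N_i$. ∎

**Lemma 5.2.** *For $k\in K$, let $S_k\subseteq N(k)\cap V(H)$ be disjoint sets, each independent in $H\cup F$ and of size at most $s^*$. There is a random proper $h$-coloring of $(H\cup F)[D]$, for a random set $D\subseteq V(H)$, with the following properties.*

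(i) *Each color class has at most $s^*$ vertices and meets at most one $S_k$.*

(ii) $\lambda\,\mathbb Eu(D)\ge(1-o(1))u(V(H))+\sum_ku(S_k)-o(t)$.

(iii) *A set $S$ disjoint from $\bigcup_kS_k$ lies in a single color class with probability at most $t^{1-|S|/(200r)}$.*

*Proof.* We maintain disjoint connected subsets of $V(G)$, called *eggs*. Each contains a *yolk* that is independent in $H\cup F$. The vertices that are neither in an egg nor discarded are partitioned into *regions*. Each region has a family of pairwise adjacent *active* eggs, which necessarily has fewer than $t$ members.

Initially the eggs are the sets $\{k\}\cup S_k$, with yolks $S_k$. Order them arbitrarily, and let the *predecessors* of each be the earlier ones. There is one region, and all the eggs are active for it. The predecessors of an egg created later are the eggs active for its region at that time. When a region splits, both parts inherit its active eggs.

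While there is a nonempty region $R$, apply to it the first possible rule below. Here $E$ ranges over the eggs active for $R$, deactivation applies only to $R$, and only edges of $H$ are marked.

1. If the yolk of $E$ has at least $s$ vertices, deactivate $E$. We call every egg with such a yolk *big*.
2. If $|N(E)\cap R|<\gamma|R|$, deactivate $E$ and mark the edges between $E$ and $R$.
3. If $|R|\le\gamma t$, mark the edges inside $R$, and make each vertex of $R$ an egg that is its own yolk.
4. If $v\in R$ has fewer than $\gamma|R|$ neighbors in $R$, split $R$ into $\{v\}$ and $R\setminus\{v\}$, and mark the edges between the parts.
5. If $\emptyset\ne S\subseteq R$ satisfies $u(S)\le\frac23u(R)$ and $u(S^+)\le\phi u(S)$, discard $S^+$, split the rest into $S$ and $R\setminus(S\cup S^+)$, and mark the edges between the parts.
6. Suppose that $N(E)\cap R$ has $\lceil t^{1/50}\rceil$ extensions $(Z,Y)$ in $H[R]$ with $|Z|\le r$, whose sets $Y$ are disjoint and each form an $F$-independent set together with the yolk of $E$. Choose one uniformly at random, move $Z$ into $E$, and add $Y$ to the yolk.
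7. Create from $R$ an egg $Z$ that is adjacent to every active egg, with $|Z|\le r$ and a yolk $Y$ satisfying $u(Z)\le\lambda u(Y)$.

If rules 1–6 do not apply, then rule 7 does. Indeed, $R$ is then expanding. For each active egg $E_i$, take a maximal family of disjoint sets $Y$ as in rule 6. Let $X_i$ consist of their vertices and the $F$-neighbors in $R$ of the yolk of $E_i$. Then $|X_i|\le(r+s)t^{1/50}\le t^{1/20}$, and Lemma 5.1 applies with $N_i=N(E_i)\cap R$. So the process ends with no nonempty region left.

We next bound the losses. In rule 5, charge the discarded weight to the vertices of $S$ in proportion to their weights. Such a split region has weight between $\gamma^2t$ and $n$, so each vertex is charged $O(\log\log t)$ times. The discarded weight is therefore $o(u(V(H)))$.

Rules 2, 4 and 5 mark edges between two sets with density at most $2\gamma$. Each pair of vertices is involved at most once in rule 2 and at most once in a split. Including rule 3, at most $3\gamma n^2=o(t^2)$ edges are marked.

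Let $D_0$ be the union of the yolks. Since $u(Z)\le\lambda u(Y)$ at every step,
$$(1-o(1))u(V(H))\le\lambda u(D_0)-(\lambda-1)\sum_ku(S_k).\tag{1}$$

Throughout the process, edges between distinct regions are marked. An edge of $H$ from an egg to a region is marked unless the egg is big or is active for that region. Moreover, of two eggs active for the same region, one is a predecessor of the other. Hence, if an unmarked edge of $H$ joins two eggs, then one of them is big or one is a predecessor of the other.

Now color the eggs. There are at most $n/s=o(t)$ big eggs, and each receives a private color. Color the others in order of creation from a palette of size $t+\lceil\varepsilon t\rceil$, choosing uniformly among the colors not used on their predecessors. Each such choice has at least $\varepsilon t$ options. Give each yolk the color of its egg. Then uncolor all classes with more than $s^*$ vertices, and both ends of every monochromatic edge of $H\cup F$. This gives (i).

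A monochromatic edge is marked or lies in $F$, and it joins two different eggs. So the expected number of such edges is $o(t^2)/(\varepsilon t)=o(t)$. Every yolk has at most $s^*$ vertices. The class of a yolk whose egg is not big has expected size at most $s+n/(\varepsilon t)\le2s$, so it is too large with probability $o(1)$. Thus (ii) follows from (1).

For (iii), we may assume that $1\le|S|\le s^*$. Let $a$ count the applications of rule 6 that add a vertex of $S$ to a yolk already meeting $S$. Let $b$ count the final yolks meeting $S$. If $S\subseteq D_0$, then $a+b\ge|S|/r$.

Rule 6 is applied at most $s|S|$ times to yolks already meeting $S$, and each application contributes to $a$ with conditional probability at most $|S|t^{-1/50}$. Hence $\Pr(a\ge j)\le(s|S|^2t^{-1/50})^j\le t^{-j/100}$. Given the eggs, $b$ specified eggs receive the same color with probability at most $(\varepsilon t)^{1-b}$. Since one of $a$ and $b$ is at least $|S|/(2r)$, (iii) follows. ∎

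*Proof of Lemma 2.4.* Let $\mathcal M$ be the set of distributions on $H$ that are supported on sets of size at most $s^*$ and satisfy
$$\mu(S)\le t^{-|S|/r^2}\quad\text{whenever }|S|\ge r^3.$$
This set is compact, convex and closed under thinning. Put $g(v)=\lambda h-d(v)\in[t,3t]$.

We claim that for all $u$ and $F$ as above there is $\nu\in\mathcal M$, supported on $F$-independent sets, such that $\nu(v)\le1/h$ for all $v$ and
$$\sum_vu(v)g(v)\nu(v)\ge(1-2\varepsilon)u(V(H))-o(t).\tag{2}$$

Apply Lemma 5.2 in $M=\lceil1/\varepsilon\rceil$ successive rounds. In the first, all $S_k$ are empty. In each later round, choose a uniformly random injection from $K$ to the $h$ colors. Let $S_k$ consist of the neighbors of $k$ that received the color of $k$ in the preceding round.

Let $D_j$ be the set colored in round $j$, and put
$$a_j=\mathbb Eu(D_j),\qquad b_j=\mathbb E\sum_{v\in D_j}\frac{u(v)d(v)}h,\qquad b_0=0.$$
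In round $j$ we have $\mathbb E\sum_ku(S_k)\ge b_{j-1}$, so $\lambda a_j-b_{j-1}\ge(1-o(1))u(V(H))-o(t)$. Let $\nu$ be the law of a uniformly random color class from a uniformly random round. The left side of (2) equals $\frac1M\sum_j(\lambda a_j-b_j)$. Since $b_M\le u(V(H))$, (2) follows.

To see that $\nu\in\mathcal M$, suppose that $S$ is monochromatic in round $j$. For each vertex of $S$, record the last round up to $j$ in which it lay outside $\bigcup_kS_k$. Some set of at least $|S|/M$ vertices records the same round. By Lemma 5.2(i), applied backwards from round $j$, this set is monochromatic in that round. So for $|S|\ge r^3$, Lemma 5.2(iii) gives
$$\nu(S)\le M2^{|S|}t^{1-|S|/(200rM)}\le t^{-|S|/r^2}.$$
This proves the claim.

Now choose $\mu\in\mathcal M$ to minimize
$$\sum_vw(v)^2+t^{2.01}\sum_{\{x,y\}}\mu(xy)^2,\qquad\text{where }w(v)=\max\{0,\,1-2\varepsilon-g(v)\mu(v)\}.$$
By thinning, we may assume that $g(v)\mu(v)\le1-2\varepsilon$ for all $v$. Comparison with the point mass on the empty set shows that $\sum\mu(xy)^2\le t^{-1.01+o(1)}$.

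Let $F$ consist of the pairs with $\mu(xy)\ge t^{-1.015}$. Its maximum degree is at most $s^*t^{0.015}\le t^{1/50}$. Apply the claim with $u=\max\{w,\gamma\}$. As $\gamma n=o(t)$, inequality (2) also holds with $w$ in place of $u$. Differentiating the objective from $\mu$ towards $\nu$ gives
$$\sum_vw(v)g(v)(\nu(v)-\mu(v))\le t^{2.01}\sum_{\{x,y\}}\mu(xy)\nu(xy)\le t^{0.995}(s^*)^2=o(t).$$
By (2), the left side is at least $\sum_vw(v)^2-o(t)$. Hence all but $o(t)$ vertices have $w(v)\le\varepsilon$, and for these
$$\mu(v)\ge\frac{1-3\varepsilon}{g(v)}\ge\frac1{(\lambda+20\varepsilon)t-d(v)}.$$

Finally, for $\theta=e^{r/200}$ we have
$$\mathcal E_\theta(\mu)\le\theta^{r^3}\sum_{\{x,y\}}\mu(xy)^2+\sum_{j\ge r^3}\big(\theta s^*t^{-1/r^2}\big)^j\le t^{-1.005}.$$
Thinning and rescaling $\varepsilon$ complete the proof. ∎

## 6. List Coloring Small Graphs

We round by a version of Rödl's nibble [Röd85]. First we show that diffuseness survives random sampling.

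**Lemma 6.1.** *Let $\mu$ be a $c$-diffuse distribution on a small graph $H$, with $\mu(v)\ge1/(4t)$ for all $v$. Let $s$ be the largest size of a set in its support, and let $1/q\ge1$ be polylogarithmic. Suppose that a random set $U$ satisfies*
$$\Pr(S\subseteq U)=(1\pm t^{-c/5})q^{|S|}\quad\text{whenever }|S|\le2s.\tag{3}$$
*Then with probability at least $1-t^{-c/40}$ there are $U'\subseteq U$ with $|U\setminus U'|\le t^{1-c/40}$ and a $(c/2)$-diffuse distribution $\nu$ on $H[U']$ such that, for all vertices and pairs in $U'$,*
$$\nu(v)=(1-t^{-c/40})\mu(v)/q,\qquad\nu(xy)\le2t^{-1-c/4}.$$

*Proof.* Let $\nu_0[I]=\mu[I]q^{-|I|}$ if $I\subseteq U$, and let $\nu_0[I]=0$ otherwise. By (3),
$$\mathbb E\,\nu_0[I]=(1\pm t^{-c/5})\mu[I],\qquad \mathbb E\,\nu_0[I]\nu_0[J]=(1\pm t^{-c/5})\mu[I]\mu[J]q^{-|I\cap J|}.$$
Let $Z$ be the total mass of $\nu_0$, and let $\theta=e^{cr}$, so that $1/q\le\sqrt\theta$. Separating the pairs $I,J$ according to whether $|I\cap J|\ge2$, we find
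$$\mathbb E(Z-1)^2\le3t^{-c/5}+\frac2q\sum_v\mu(v)^2+2\mathcal E_\theta(\mu)=O(t^{-c/5}),$$
$$\mathbb E\sum_{v\in U}\Big(\nu_0(v)-\frac{\mu(v)}q\Big)^2\le\frac{4t^{-c/5}}q\sum_v\mu(v)^2+2s\,\mathcal E_\theta(\mu)\le t^{-1-c/5+o(1)},$$
and $\mathbb E\,\mathcal E_{\sqrt\theta}(\nu_0)\le2t^{-1-c}$. By Markov's inequality, the following all hold with the required probability:

- $|Z-1|\le t^{-c/20}$;
- $|\nu_0(v)-\mu(v)/q|\le t^{-1-c/20}$ for all but $t^{1-c/20}$ vertices of $U$;
- $\sum\nu_0(xy)^2\le\mathcal E_{\sqrt\theta}(\nu_0)\le\frac12t^{-1-c/2}$.

By the last inequality, the sets containing a pair with $\nu_0(xy)>t^{-1-c/4}$ have total mass at most $t^{-c/4}$. Move this mass to the empty set. At most $st^{1-c/5}$ of the values $\nu_0(v)$ fall by more than $t^{-1-c/20}$. Remove both kinds of exceptional vertices, divide by $Z$, and thin. ∎

**Lemma 6.2.** *If $H$ and $\mu$ are as in Lemma 6.1, then $H$ is $f$-list-colorable for $f(v)=(1+\varepsilon)/\mu(v)$.*

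*Proof.* We may assume that the lists have size at most $5t$. Put $\delta=\varepsilon/10$, $q_j=(1-\delta)^j$ and $g=\min_v1/\mu(v)$. Let $J$ be least such that $q_J\mathsf v(H)\le\delta g/4$. Then $1/q_J$ is polylogarithmic and $J=O(\log\log t)$.

Independently put each color in bin $j\in\{0,\ldots,J-1\}$ with probability $(1-\delta)\delta q_j$, and otherwise in a reserve. By the Chernoff bound, we can fix an outcome in which every list $L(v)$ has at least $(1+3\delta)\delta q_j/\mu(v)$ colors in each bin $j$, and at least $\delta g/2$ colors in the reserve.

We construct random sets $V(H)=U_0\supseteq\dots\supseteq U_J$ such that $U_j$ satisfies (3) with $q=q_j$. Given $U_j$, take $U'$ and $\nu$ from Lemma 6.1, with $U'=\emptyset$ if its conclusion fails. If $v\in U'$ has $\ell_v$ colors in bin $j$, then $(1-\nu(v))^{\ell_v}\le1-\delta$. Thin $\nu$ so that equality holds.

For each color in bin $j$, independently sample a set from $\nu$, and give the color to those uncolored members that have it in their lists. Set aside each vertex of $U_j\setminus U'$ independently with probability $\delta$. Let $U_{j+1}$ consist of the vertices of $U_j$ that are neither colored nor set aside.

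Each vertex survives with probability exactly $1-\delta$. By the Bonferroni inequalities, the probability that one sample misses a set $T$ differs from $\prod_{v\in T}(1-\nu(v))$ by at most $\sum_{\{x,y\}\subseteq T}(\nu(xy)+\nu(x)\nu(y))$. Each pair of vertices shares at most $5t$ colors. Hence a set $S\subseteq U_j$ with $|S|\le2s$ survives with probability $(1\pm t^{-c/4+o(1)})(1-\delta)^{|S|}$. Multiplying these estimates over the rounds so far gives (3) for $U_{j+1}$.

The expected number of vertices left uncolored is at most
$$q_J\mathsf v(H)+J(t+\mathsf v(H))t^{-c/40}<\delta g/2.$$
So in some outcome they can be colored greedily from the reserve. ∎

*Proof of Lemma 2.5.* Put $f=(1+2\varepsilon)p((\lambda+\varepsilon)t-d)$. Let $\xi$ be the least number of vertices whose deletion makes $H_p$ an $f$-list-colorable graph. By Lemmas 2.4, 6.1 and 6.2, we have $\xi=o(pt)$ with probability $1-o(1)$.

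Adding or removing one vertex changes $\xi$ by at most one. By McDiarmid's inequality, $|\xi-\mathbb E\xi|\le\varepsilon pt/3$ with probability at least $1-\exp(-t^{2/3})$. Hence $\xi\le\varepsilon pt$ with at least this probability.

In that event, color the $\xi$ vertices greedily first. This shows that $H_p$ is $(f+\varepsilon pt)$-list-colorable. Since $f+\varepsilon pt\le p((\lambda+8\varepsilon)t-d)$, the lemma follows after rescaling $\varepsilon$. ∎

## 7. List Coloring Graphs of Quasipolynomial Order

Let $C$, $H$ and $d$ be as in Theorem 2.2, and let $G$ and $K$ witness that $d$ is admissible. Put
$$\Lambda=\log^{3C+9}t,\qquad M=\lceil1/\varepsilon\rceil,\qquad A=\lceil\Lambda^{M+1}\rceil.$$

**Definition 7.1.** A *schedule* is a sequence of disjoint sets $Q_1,Q_2,\ldots\subseteq V(H)$, each of size at most $A^{50}t$, together with admissible functions $d_i$ for the graphs $H[Q_i]$, such that for all $v\in Q_i$,
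$$d(v)+|N(v)\cap(Q_1\cup\dots\cup Q_{i-1})|\le d_i(v)+3\varepsilon t.\tag{4}$$

**Lemma 7.2.** *For every positive weight function $u$ with $u(V(H))=1$, some schedule covers weight at least $1-4\varepsilon$.*

*Proof.* Let $V_j=\{v:\Lambda^{-j-1}<tu(v)\le\Lambda^{-j}\}$ for $j\ge1$, and let $V_0$ contain the remaining vertices. Delete the sets $V_j$ with $j\ge1$ in one residue class modulo $M$, chosen so that the deleted weight is at most $\varepsilon$. The other sets form *blocks* of consecutive indices, which we order from heaviest to lightest. The block containing index $0$ has at most $\Lambda^Mt$ vertices. We take it as $Q_1$, with $d_1=d$.

For each later block $W$, let $X$ be the union of $K$ and the earlier blocks. Apply Lemma 4.4 with $b=\lceil\log^{C+2}t\rceil$, and delete the resulting set $Y$. It has size $o(\Lambda)|X|$. Every vertex of $X$ is at least $\Lambda$ times as heavy as every vertex of $W$, if we count the vertices of $K$ as having weight $1/t$. The weights decrease geometrically from block to block, so all the sets $Y$ together have weight $o(1)$.

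In $H[W\setminus Y]$, grow a ball until the next distance layer has at most $\varepsilon$ times its weight. Set the ball aside, delete that layer, and repeat. Over all blocks this costs weight at most $\varepsilon$. The balls within a block are pairwise nonadjacent. Since weights within $W$ differ by a factor of at most $\Lambda^M$, each ball has radius at most $\log^{C+1}t$.

Consider a ball $B$, and let $T$ consist initially of its center. While some $v\in B$ has more than $\varepsilon t$ neighbors in $X\setminus N(T)$, add to $T$ a shortest path in $B$ from the center to $v$. Lemma 4.4 implies that $|N(T)\cap X|<(1+\varepsilon)t$ as long as $|T|\le b$. So this stops within $1/\varepsilon+2$ steps, with $|T|\le b$. Contracting the model given by that lemma yields an admissible function $d_B$ for $H[B]$ with $d_B(v)\ge|N(v)\cap X|-2\varepsilon t$.

Finally, delete the vertices of degree more than $At$ in $H[B]$, and apply Lemma 4.3 to the rest. Delete also the vertices incident with more than $\varepsilon t$ of the edges removed by that lemma. By Theorem 3.1, we have deleted at most $(2\log t+12/\varepsilon)|B|/A$ vertices, of weight at most $\varepsilon u(B)$. What remains of $B$ is partitioned into sets of size at most $A^{50}t$, and each vertex has at most $\varepsilon t$ neighbors in the other sets. Append these sets to the schedule with the function $d_B$. Then (4) holds. ∎

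*Proof of Theorem 2.2.* By Lemma 7.2 and the minimax theorem, some random schedule covers each vertex with probability at least $1-4\varepsilon$. By the Chernoff bound, there are $m=\lceil\log^{C+1}t\rceil$ schedules such that each vertex is covered by at least $(1-5\varepsilon)m$ of them.

Assign each vertex of $H_p$ independently to a uniformly random schedule that covers it. The set of vertices assigned to a given schedule can be coupled to lie in $H_{p'}$, where $p'=p/((1-5\varepsilon)m)$. By Lemma 2.5, the Chernoff bound and a union bound, with probability at least $1-e^{-\sqrt t}$ the following hold for every schedule.

- The assigned vertices of each $Q_i$ induce a $p'((\lambda+\varepsilon)t-d_i)$-list-colorable graph.
- Each $v\in Q_i$ has at most $p'(d_i(v)-d(v)+4\varepsilon t)$ assigned neighbors in $Q_1\cup\dots\cup Q_{i-1}$.

The second statement uses (4).

Suppose that these hold, and take lists of size $\lceil p((\lambda+30\varepsilon)t-d(v))\rceil$. Split the colors randomly into $m$ palettes, one for each schedule. In some outcome, every list has at least
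$$(1-\varepsilon)\frac pm\big((\lambda+30\varepsilon)t-d(v)\big)\ge p'\big((\lambda+5\varepsilon)t-d(v)\big)$$
colors in each palette. For each schedule, we can now color the assigned vertices of $Q_1,Q_2,\ldots$ in turn from its palette. Rescaling $\varepsilon$ gives the theorem. ∎

## 8. List Coloring Graphs of Arbitrary Order

In a graph of unbounded order, there need not be a partition of the colors that splits every list evenly. We therefore draw a fresh random palette for each piece, as in the deletion argument of [Pos20]. The pieces overlap, and we arrange that the lists and the set of uncolored vertices shrink at the same rate.

*Proof of Theorem 1.4.* Let $G$ have no $K_t$ minor. It suffices to color $G$ from lists of size $k=\lceil(\lambda+30\varepsilon)t\rceil$. Put
$$\delta=\varepsilon^4,\quad J=\Big\lceil\frac{\log(1/\varepsilon)}\delta\Big\rceil,\quad B=\lceil J/\varepsilon^2\rceil,\quad m=\lceil\log^5t\rceil,$$
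$$M_j=B^j,\qquad q_j=e^{-\delta(J-j)},\qquad\pi_j=\frac\delta{mM_j}.$$
Note that $q_1\ge\varepsilon$ and $1-\varepsilon\le\delta\sum_{j=1}^Jq_j\le1+\delta$.

Take heights from Lemma 4.5 with $M=M_J$. Call a neighbor $w$ of $v$ an *upper neighbor* if $\operatorname{ht}(w)\ge\operatorname{ht}(v)+2$. By Lemma 4.5(ii), $v$ has fewer than $t$ upper neighbors. The *rank* of $w$ relative to $v$ is the least $i\le J$ with $\operatorname{ht}(w)-\operatorname{ht}(v)<M_i$, or $J+1$ if there is no such $i$. Let $n_i(v)$ count the upper neighbors of rank $i$, so that $n_0(v)=0$.

**Step 1: Clusters.** For an integer $a$ and $1\le j\le J$, define the *window* $W_{a,j}=\{v:a-M_j<\operatorname{ht}(v)\le a\}$. It induces a graph of maximum degree $t^{O(1)}$. In this step, neighborhoods and distances are taken in that graph.

We claim that each window has $m$ partitions into *clusters* with two properties. First, any two vertices of a cluster are at distance at most $\log^2t$. Second, each vertex $v$ is *interior*, meaning that $N[v]$ lies in one cluster, in at least $(1-\varepsilon)m$ of the partitions. Note that every ball of radius $\log^2t$, and so every cluster, has at most $\exp(\log^4t)$ vertices.

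Apply Theorem 3.2 with $\Delta=\log^2t$, and let $y_Q$ be the probability that $Q$ is a part. Give each $Q$ with $y_Q>0$ an independent exponential clock of rate $y_Q$. Assign each $v$ to the earliest $Q$ that contains $N[v]$. This defines a partition.

Every set that competes for a vertex of $N[v]$ contains $v$, so these sets have total rate at most $1$. The sets containing the ball of radius $2$ about $v$ have total rate $1-o(1)$. Hence $v$ is interior with probability $1-o(1)$.

Among $m$ independent such partitions, the requirement at $v$ fails with probability at most $e^{-\varepsilon^2m}$. This event depends only on the clocks of sets containing $v$, so the Local Lemma proves the claim.

A *round* is a window $W_{a,j}$ together with one of its $m$ partitions. It has *top* $a$ and *scale* $j$, and the *depth* of $v$ in it is $a-\operatorname{ht}(v)$. Each vertex lies in $m$ rounds of scale $j$ at each depth $0,\ldots,M_j-1$.

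**Step 2: Assigning vertices to rounds.** A round of scale $j$ is *available* to $v$ if $v$ is interior in it, the depth of $v$ lies in $[M_{j-1},M_j-2]$, and
$$n_{j-1}(v)+n_j(v)\le\varepsilon^2t.\tag{5}$$
Give each round of scale $j$ the weight $\pi_jq_j$. At most $2/\varepsilon^2$ scales violate (5). So the rounds available to $v$ have total weight at least
$$1-\varepsilon-2\delta/\varepsilon^2-(\varepsilon+2/B)(1+\delta)\ge1-3\varepsilon.$$
Let each vertex independently choose an available round, with probability proportional to weight. A given round of scale $j$ is then chosen with probability at most $p_j:=(1+4\varepsilon)\pi_jq_j$. We claim that some outcome has the following properties.

(a) For every cluster of a round with top $a$ and scale $j$, the vertices of the cluster that choose this round induce a $p_j((\lambda+\varepsilon)t-d_a)$-list-colorable graph. Here $d_a(v)$ is the number of neighbors of $v$ of height at least $a+2$.

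(b) For every $v$ and $i\le J+1$, at most $(1+5\varepsilon)q_in_i(v)+t^{0.9}$ upper neighbors of rank $i$ choose a scale at most $i$.

(c) For every $v$, at most $\varepsilon^2t$ upper neighbors choose a round whose scale exceeds their rank and whose window omits $v$.

By Lemma 4.5(ii) and Theorem 2.2, each instance of (a) fails with probability at most $e^{-\sqrt t}$.

Property (b) is trivial for $i=J+1$. For $i\le J$, each neighbor is counted in (b) with probability at most $(1+4\varepsilon)\delta\sum_{j\le i}q_j\le(1+5\varepsilon)q_i$. It is counted in (c) with probability at most $(1+4\varepsilon)\delta\sum_{j>i}q_jM_i/M_j\le2/B$. So by Hoeffding's inequality, each instance of (b) or (c) also fails with probability at most $e^{-\sqrt t}$.

Each of these events involves at most $\exp(\log^4t)$ choices. Neighbors of rank $J+1$ are irrelevant to (b) and (c), so by Lemma 4.5(i) each choice is involved in $t^{O(1)}$ events. The Local Lemma proves the claim, and we fix such an outcome.

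**Step 3: Coloring.** Process the rounds in decreasing order of their tops, breaking ties arbitrarily, and maintain a current list $L(v)$ for each uncolored vertex. In a round of scale $j$, choose for each cluster $Q$ a set $P$ of colors such that
$$\big|\,|L(v)\cap P|-\pi_j|L(v)|\,\big|\le t^{2/3}$$
for all uncolored $v\in Q$. A random set of density $\pi_j$ has this property with positive probability.

Using only colors of $P$, color from their lists the vertices of $Q$ that chose this round. Delete $P$ from the lists of the other uncolored vertices of $Q$. From the list of each uncolored vertex outside the window, delete the colors of its newly colored neighbors.

The newly colored vertices are interior, so the coloring stays proper. It remains to show that their lists are long enough for (a) to apply.

Suppose that $v$ chose the present round, with top $a$ and scale $j$. Its list has shrunk in two ways. Each earlier round of scale $i$ containing $v$ multiplied its size by $1-\pi_i$, up to an additive error $t^{2/3}$. The total of these errors is $o(t)$. Also, $v$ lost at most one color to each neighbor $w$ colored in an earlier round whose window omitted $v$. Such a $w$ is an upper neighbor, by the restriction on depths. Hence
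$$|L(v)|\ge k\Pi-\sum_w\Pi_w-o(t),\tag{6}$$
where $\Pi$ is the product of all the factors $1-\pi_i$ so far, and $\Pi_w\le1$ is the product of those applied after $w$ was colored.

In earlier rounds containing $v$, its depth was at least $M_{j-1}$. These rounds therefore have scale at least $j$, and so
$$\Pi\ge(1-o(1))e^{-\delta(J-j+1)}\ge(1-\varepsilon)q_j.$$

Now consider a neighbor $w$ counted in (6), and let $i$ be its rank. By (c) and (5), with at most $2\varepsilon^2t$ exceptions, $w$ chose a scale at most $i$ and $i\notin\{j-1,j\}$. If $i\le j-2$, then the top of the round of $w$ is less than $\operatorname{ht}(v)+2M_{j-2}\le a$, so $w$ has not yet been colored. Thus $i>j$.

The top of the round of $w$ is at least $\operatorname{ht}(v)+M_{i-1}$. So every round containing $v$ at a depth in $[M_j,M_{i-1})$ occurs between the rounds of $w$ and $v$. For each scale from $j+1$ to $i-1$, this includes at least a fraction $1-1/B$ of the rounds containing $v$. Therefore
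$$\Pi_w\le e^{-\delta(i-1-j)(1-1/B)}\le(1+\varepsilon)q_j/q_i.$$

Every upper neighbor of rank greater than $j$ has height at least $\operatorname{ht}(v)+M_j\ge a+2$, so $\sum_{i>j}n_i(v)\le d_a(v)$. Using (b) and $q_j\ge\varepsilon$ in (6), we obtain
$$|L(v)|\ge q_j\big((1-\varepsilon)k-(1+7\varepsilon)d_a(v)-3\varepsilon t\big)\ge q_j\big((\lambda+17\varepsilon)t-d_a(v)\big).$$
It follows that
$$|L(v)\cap P|\ge\pi_j|L(v)|-t^{2/3}\ge p_j\big((\lambda+\varepsilon)t-d_a(v)\big).$$
So (a) applies in every round, and the procedure colors all of $G$. ∎

## References

[AS16] N. Alon and J. Spencer. *The Probabilistic Method*, 4th edition. Wiley, 2016.

[BJW11] J. Barát, G. Joret and D. R. Wood. Disproof of the List Hadwiger Conjecture. *Electron. J. Combin.* 18 (2011), P232.

[CF25] J. Conroy and A. Filtser. How to protect yourself from threatening skeletons: optimal padded decompositions for minor-free graphs. *Proc. STOC*, 2025.

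[DP25] M. Delcourt and L. Postle. Reducing linear Hadwiger's conjecture to coloring small graphs. *J. Amer. Math. Soc.* 38 (2025).

[GX26a] Y. Gu and R. Xu. A shorter proof of the linear list Hadwiger conjecture. arXiv:2610.01946.

[GX26b] Y. Gu and R. Xu. An asymptotically tight bound on the defect in the list version of Hadwiger's conjecture. arXiv:2612.39746.

[Had43] H. Hadwiger. Über eine Klassifikation der Streckenkomplexe. *Vierteljschr. Naturforsch. Ges. Zürich* 88 (1943).

[KM07] K. Kawarabayashi and B. Mohar. A relaxed Hadwiger's conjecture for list colorings. *J. Combin. Theory Ser. B* 97 (2007).

[KN21] M. Krivelevich and R. Nenadov. Complete minors in graphs without sparse cuts. *Int. Math. Res. Not.* (2021).

[Kos84] A. V. Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. *Combinatorica* 4 (1984).

[Nor26] S. Norin. Preprint, arXiv:2612.26943.

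[NP20] S. Norin and L. Postle. Connectivity and choosability of graphs with no $K_t$ minor. arXiv:2004.10367.

[NS26] S. Norin and R. Steiner. A proof of the linear Hadwiger conjecture. arXiv:2610.05291.

[OAI26a] OpenAI. A counterexample to Hadwiger's conjecture. Preprint, 2026.

[OAI26b] OpenAI. A linear list-coloring bound in terms of the Hadwiger number. Preprint, 2026.

[Pos20] L. Postle. Further progress towards the list and odd versions of Hadwiger's conjecture. arXiv:2010.05999.

[PRS94] S. Plotkin, S. Rao and W. D. Smith. Shallow excluded minors and improved graph decompositions. *Proc. SODA*, 1994.

[PW26] L. Postle and D. R. Wood. Every $K_{t+1}$-minor-free graph is $200t$-colourable. arXiv:2612.07294. Revised with S. Oum as: Every $K_{t+1}$-minor-free graph is $30t$-colourable.

[Röd85] V. Rödl. On a packing and covering problem. *European J. Combin.* 6 (1985).

[RS98] B. Reed and P. Seymour. Fractional colouring and Hadwiger's conjecture. *J. Combin. Theory Ser. B* 74 (1998).

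[SJ89] A. Sinclair and M. Jerrum. Approximate counting, uniform generation and rapidly mixing Markov chains. *Inform. and Comput.* 82 (1989).

[Ste22] R. Steiner. Improved lower bound for the list chromatic number of graphs with no $K_t$ minor. *Combin. Probab. Comput.* 31 (2022).

[Tho84] A. Thomason. An extremal function for contractions of graphs. *Math. Proc. Cambridge Philos. Soc.* 95 (1984).

[Voi93] M. Voigt. List colourings of planar graphs. *Discrete Math.* 120 (1993).

[Woo26] D. R. Wood. Hadwiger's conjecture and chordal partitions. arXiv:2612.31855.
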